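\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{example}[thm]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\f}{\mathcal{F}}
\newcommand{\s}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\p}{\mathcal{P}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DD}{\Delta}
\newcommand{\sm}{\setminus}
\newcommand{\es}{\emptyset}
\newcommand{\sub}{\subset}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Var}{Var}

\title{Global hypercontractivity and Tur\'an problems\\ of unbounded uniformity}
\author{Claude}
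\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Lov\'asz Local Lemma shows that a large $k$-uniform hypergraph of density $1-c/(k\DD)$ contains any given $k$-uniform hypergraph of maximum degree $\DD$. Densities that do not tend to $1$ with $k$ were known to suffice for special classes, such as matchings and the expanded hypergraphs studied by Keevash, Lifshitz, Long and Minzer, in which almost every vertex has degree one.

We remove the dependence on the uniformity for all hypergraphs. For any $\DD$ and $\eps>0$ there is $\delta>0$ such that, for every $k$ and $n$, every $k$-graph on $n$ vertices of density at least $1-\delta$ contains every $k$-graph of maximum degree $\DD$ on at most $(1-\eps)n$ vertices. Each edge may be given its own host. We deduce a local lemma for symmetric events whose hypothesis involves only the number of events per variable, and so allows the dependency degree to be arbitrarily large. The proof applies global hypercontractivity to the conditioned measures that appear in the inductive proof of the Local Lemma, and combines this with a decomposition of an arbitrary bounded degree hypergraph into layers.
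\end{abstract}

\section*{Introduction}

A basic principle of Extremal Graph Theory is that the density needed to force a graph $H$ is controlled by its maximum degree $\DD$. By the Erd\H{o}s--Stone Theorem, any density above $1-1/\DD$ is enough when $H$ is fixed. By a theorem of Sauer and Spencer \cite{SaSp}, a similar condition on the minimum degree is enough even when $H$ is spanning.

For $k$-graphs ($k$-uniform hypergraphs) the general tool is the Lov\'asz Local Lemma \cite{EL}. An edge may meet about $k\DD$ others, so this asks for density $1-c/(k\DD)$, and says less and less as $k$ grows. In contrast, the Analysis of Boolean functions has produced Tur\'an theorems that remain effective for all large $k$. Keller and Lifshitz \cite{KL} treated expanded hypergraphs with a fixed number of edges, and Keevash, Lifshitz, Long and Minzer \cite{KLLM} used their theory of global hypercontractivity to treat bounded degree expansions with linearly many vertices. In an expansion, however, each edge shares only boundedly many of its vertices. Two new difficulties appear for a general hypergraph.
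\begin{itemize}
\item \emph{Dependence:} every vertex of an edge may be shared with a different edge, so there is no bounded core to embed first, and no private vertices with which to finish.
\item \emph{Scales:} whether an edge is correctly embedded may be decided by its first $k/2$ vertices, by its last vertex, or at any of the $\log k$ scales in between. We cannot afford a constant loss at each scale.
\end{itemize}

\subsection*{Main contribution}

We show that the uniformity plays no role in the principle above.
\begin{itemize}
\item A density of $1-\delta(\DD,\eps)$ forces every hypergraph of maximum degree $\DD$ that covers at most a $1-\eps$ fraction of the vertices. There is no assumption on its structure, its uniformity or the size of the host.
\item In particular, hypergraphs of maximum degree $\DD$ have Tur\'an densities bounded away from $1$, over all uniformities simultaneously.
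\item Symmetric events of equal arity can all be avoided once their probabilities are small in terms of the number of events per variable.
\end{itemize}
These results are qualitative in $\DD$. The proof gives a very poor value of $\delta$, and it does not determine any Tur\'an number exactly. We conjecture the optimal form in the concluding remarks.

\subsection*{Structure of the paper}

The paper has three parts. The first states the results and compares them with earlier work. The second contains the analytic tools, which embed one set of vertices at a time. The third organises the vertices into layers to which these tools apply, and completes the proof.

\part{Results}

Section \ref{sec:turan} presents the embedding theorem. Section \ref{sec:lll} presents its probabilistic form and outlines the argument.

\section{Hypergraph Tur\'an numbers}\label{sec:turan}

The Tur\'an number $\ex(n,H)$ of a $k$-graph $H$ is the largest size of an $H$-free family $\f\sub\binom{[n]}{k}$. The Tur\'an density $\pi(H)$ is the limit of $\ex(n,H)/\binom nk$ as $n\to\infty$. We write $\mu(\f)=|\f|/\binom nk$. The degree of a vertex is the number of edges containing it; we allow $H$ to have repeated edges, counted with multiplicity. Our main theorem is the following cross containment result.

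\begin{thm}\label{thm:main}
For any $\DD\ge1$ and $\eps\in(0,1)$ there is $\delta>0$ such that the following holds for all $k$ and $n$. Let $H$ be a $k$-graph with maximum degree at most $\DD$ and at most $(1-\eps)n$ vertices. For each edge $e$ of $H$ let $\f_e\sub\binom{[n]}{k}$ with $\mu(\f_e)\ge1-\delta$. Then there is an injection $\phi\colon V(H)\to[n]$ with $\phi(e)\in\f_e$ for every edge $e$.
\end{thm}

\begin{cor}\label{cor:turan}
For $H$ as in Theorem \ref{thm:main} we have $\ex(n,H)<(1-\delta)\binom nk$. In particular, $\pi(H)\le1-\delta(\DD)$ for every uniform hypergraph $H$ of maximum degree at most $\DD$, where $\delta(\DD)>0$ depends only on $\DD$.
\end{cor}

\subsection{General hypergraphs}

Lu and Sz\'ekely \cite{LS} extended the Local Lemma to random injections, and obtained a packing theorem for hypergraphs in which the missing density may be of order $1/(k\DD)$. The packing theorems of R\"odl, Ruci\'nski and Taraz \cite{RRT} and of Conlon \cite{Con} use degrees of larger sets of vertices. Two classical bounds have no additional factor of $k$ (see the survey \cite{Kee}). De Caen proved $\pi(H)\le1-1/\DD$ when $H$ is a clique, and Sidorenko proved $\pi(H)\le 1-1/(s-1)$ when $H$ has $s\ge2$ edges.

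As far as we know, Corollary \ref{cor:turan} is new already for Tur\'an densities with $\DD=2$. For example, let $H$ have $k+1$ edges, any two sharing one vertex and no three sharing a vertex. The Local Lemma and Sidorenko's theorem both give $\pi(H)\le1-\Omega(1/k)$, whereas we obtain $\pi(H)\le1-\Omega(1)$.

Some dependence on $\DD$ is necessary, as $\pi(K_{\DD+1})=1-1/\DD$. Some slack $\eps$ is also necessary, as a dense host may have isolated vertices.

\subsection{Matchings and expansions}

The case $\DD=1$ is the setting of the Erd\H{o}s Matching Conjecture, where much sharper results are available. Frankl \cite{Fra} proved the conjecture when the matching covers up to about half of the vertices. Very recently, Iarovikova et al.\ \cite{IKK} proved it for all but finitely many values of the parameters, and Ling \cite{Ling} did the same for its cross version.

The $k$-expansion of an $r$-graph is obtained by adding $k-r$ new vertices to each edge. For expansions of $r$-graphs with $s$ edges and maximum degree $\DD$, the results of \cite{KLLM} give asymptotic, and often exact, Tur\'an numbers for $C\le k\le n/Cs$, where $C$ depends on $r$ and $\DD$. One step in their proof embeds the underlying $r$-graph into nearly complete $r$-graphs, with a required density that depends on $r$. Theorem \ref{thm:main} shows that this density can be taken independent of $r$.

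\section{A local lemma for symmetric events}\label{sec:lll}

For general events, the Local Lemma is tight up to a constant factor in terms of the dependency degree, by a theorem of Shearer \cite{She}. For symmetric events the dependency degree turns out to be the wrong parameter.

\begin{thm}\label{thm:lll}
For any $\DD$ there is $\delta>0$ such that the following holds for all $k$. Let $(\xi_v)_{v\in V}$ be finitely many i.i.d.\ random variables, with values in any measurable space. Let $B_1,\dots,B_N$ be events, each determined by some $k$ of the variables and invariant under permutations of those $k$ variables. Suppose that each variable is used by at most $\DD$ events and that all $\PP(B_i)\le\delta$. Then with positive probability no $B_i$ occurs.
\end{thm}

\begin{proof}
Let $2\delta$ be given by Theorem \ref{thm:main} with $\eps=1/2$. Take $n$ independent samples $y_1,\dots,y_n$ from the common distribution. Let $\f_i$ consist of the sets $Y\in\binom{[n]}{k}$ for which $B_i$ fails on $(y_a)_{a\in Y}$; this is well defined by symmetry. Then $\mu(\f_i)$ has mean at least $1-\delta$ and variance at most $k^2/n$. For large $n$, Theorem \ref{thm:main} therefore shows that with positive probability $(y_{\phi(v)})_{v\in V}$ avoids all the events for some injection $\phi$. Each of these finitely many vectors is distributed as $(\xi_v)_{v \in V}$.
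\end{proof}

By Chebyshev's inequality we obtain a nonlinear discrepancy theorem.

\begin{cor}
Let $g_1,\dots,g_N$ be square integrable functions of i.i.d.\ variables, each symmetric in the $k$ variables that it uses, with each variable used at most $\DD$ times. Then with positive probability $|g_i-\E g_i|\le C\sqrt{\Var g_i}$ for all $i$, where $C$ depends only on $\DD$.
\end{cor}

For linear constraints, bounds that depend on the number of constraints per variable go back to Beck and Fiala \cite{BF}, and Harris and Srinivasan \cite{HS} developed a form of the Local Lemma adapted to them. Theorem \ref{thm:lll} assumes nothing about the form of the events beyond symmetry.

\begin{example}
Let $\xi_1,\dots,\xi_k$ be uniform on $[0,1]$ and let $p=k^{-1}\log k$. The events $\{\xi_i\le p\}$ for $i\in[k]$, together with $\{\min_i\xi_i>p\}$, cover the whole space. Each has probability at most $p$, and each variable is used twice. So the arities in Theorem \ref{thm:lll} cannot be arbitrary. Padding the unary events with irrelevant private variables shows that symmetry cannot be dropped either.
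\end{example}

\subsection{Outline of the proof}

We embed the vertices in stages, and track the \emph{risk} of each edge, which is the probability that it fails under a random completion. Suppose first that a stage leaves a constant fraction of every edge unembedded. By symmetry, each vertex then has a small influence on the risks. We follow the inductive proof of the Local Lemma with smooth weights in place of indicators. The usual step of discarding all neighbours of an edge is too costly. Instead we show that the law of the image of the edge has a density whose square root is global and has bounded total influence. By global hypercontractivity, such a density cannot concentrate on a small set.

This does not let us finish an edge. To do so, we find a large \emph{cell} inside it, such that every edge meeting the cell either contains it or has many vertices still to be embedded later. The latter edges are its \emph{helpers}. The helpers must be finished in turn, so we need a chain of about $\log k$ layers. We construct the chain so that each edge takes part in at most three layers, which prevents the losses from accumulating.

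\part{Hypercontractivity and conditioning}

In Section \ref{sec:ui} we derive the consequence of global hypercontractivity that we need. In Section \ref{sec:steps} we prove three lemmas for extending a partial embedding.

\subsection*{Notation}

We fix $\DD$ and $\eps$ for the rest of the paper. Let $H$ and $(\f_e)$ be as in Theorem \ref{thm:main}. Write $V$ and $E$ for the vertex and edge sets of $H$, let $N=|E|$, and let $E(v)$ be the set of edges containing $v$. Isolated vertices can be embedded last, so we assume there are none. Note that $Nk\le\DD n$. If $N<1/\delta$ then a random injection succeeds with positive probability. So we may assume that $N\ge1/\delta$ is large, and in particular that $k\le\eps n/4$.

A \emph{partial embedding} is an injection from a subset of $V$ to $[n]$. Given one, we call the other vertices of $V$ \emph{free}, write $U\sub[n]$ for the set of unused vertices, and let $\phi$ be a uniformly random injective extension. We add $n-|V|\ge\eps n$ dummy vertices, and call the free and dummy vertices \emph{positions}. Thus $\phi$ gives a uniformly random bijection from the positions to $U$. For a function $f$ of $\phi$, we write $f^{ij}$ for its value after exchanging the images of positions $i$ and $j$.

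For $G\sub E$ let $B_G$ be the event that $\phi(e)\notin\f_e$ for some $e\in G$. The \emph{risk} of $G$ is $x_G=\PP(B_G)$, and we write $x_e=x_{\{e\}}$. Initially all $x_e\le\delta$. Our aim is to embed all of $V$ so that all $x_e<1$.

We write $a\ll b$ to mean that $a$ is sufficiently small in terms of $b$, $\DD$ and $\eps$.

\section{Uniform integrability of global densities}\label{sec:ui}

For $f$ in $L^2$ of a product space, let $f=\sum_Sf^{=S}$ be its Efron--Stein decomposition, and let $\mathrm{T}_\rho f=\sum_S\rho^{|S|}f^{=S}$. For $\rho\in[0,1]$ this operator is a contraction on $L^4$. We write $f_{S\to y}$ for the restriction of $f$ that sets the coordinates in $S$ to $y$.

Global hypercontractivity was introduced in \cite{KLLM}. We use the following form for general product spaces, which is contained in the work of Keller, Lifshitz and Marcus \cite{KLM} (see also \cite{codes}).

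\begin{thm}\label{thm:gh}
There is an absolute constant $c\in(0,1)$ such that the following holds. Suppose $r\ge1$ and $\|f_{S\to y}\|_2\le r^{|S|}$ for every set $S$ of coordinates, including $S=\es$, and almost every $y$. Then $\|\mathrm{T}_{c/r}f\|_4\le1$.
\end{thm}

The theorem is usually stated for finite spaces. It extends to products of $[0,1]$, as the hypothesis is preserved by averaging over dyadic boxes. We apply it to functions on a slice.

\begin{lem}\label{lem:ui}
For any $r\ge1$ and $I,\zeta>0$ there is $\zeta'>0$ such that the following holds. Let $1\le w\le|U|/4$, and let $(\Y,\Y')$ be a uniformly random pair of $w$-subsets of $U$ with $|\Y\cap\Y'|=w-1$. Suppose that $g\colon\binom Uw\to\mathbb{R}$ satisfies
\begin{enumerate}[(a)]
\item $\E[g(\Y)^2\mid T\sub\Y]\le r^{|T|}$ for all $T\sub U$ with $0\le|T|\le w$, and
\item $w\,\E[(g(\Y)-g(\Y'))^2]\le I$.
\end{enumerate}
Then $\E[hg^2]\le\zeta$ for any $h\colon\binom Uw\to[0,1]$ with $\E h\le\zeta'$.
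\end{lem}

\begin{proof}
Give the elements of $U$ independent uniform labels in $[0,1]$, and let $\Y$ consist of the $w$ elements with the smallest labels. In this way we regard $g$ and $h$ as functions on $[0,1]^U$.

Resampling one label changes $\Y$ with probability at most $2w/|U|$, and any change is a single exchange. After summing over the labels, all adjacent pairs of sets have equal weight. So (b) gives
\[ \sum_S|S|\,\|g^{=S}\|_2^2\le I. \]

Now fix the labels on $S\sub U$. Given also that $\Y\cap S=T$, the set $\Y$ is uniform among the $w$-sets with this trace. For a uniform $w$-set and any possible trace $T$ we have $\PP(\Y\cap S=T\mid T\sub\Y)\ge4^{-|S|}$. Indeed, if $|S|\le|U|/2$ then each successive element of $S\sm T$ is missed with probability at least $1/2$, and otherwise the probability is at least $2^{-|U|}$. So (a) gives $\|g_{S\to y}\|_2^2\le(4r)^{|S|}$. By Theorem \ref{thm:gh} we have $\|\mathrm{T}_\rho g\|_4\le1$ for $\rho=c/\sqrt{4r}$.

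For an integer $d\geq 1$ put $g_2=(\mathrm{Id}-\mathrm{T}_\rho)^dg$ and $g_1=g-g_2$. Then $g_1$ is a signed sum of fewer than $2^d$ functions $\mathrm{T}_\rho^jg$ with $j\ge1$, so $\|g_1\|_4\le2^d$. Also
\[ \|g_2\|_2^2\le I\sup_{j\ge1}\frac{(1-\rho^j)^{2d}}{j}, \]
which is at most $\zeta/4$ for some $d=d(r,I,\zeta)$. By Cauchy--Schwarz,
\[ \E[hg^2]\le2\E[hg_1^2]+2\|g_2\|_2^2\le2\cdot4^d\sqrt{\zeta'}+\zeta/2, \]
and this is at most $\zeta$ for small $\zeta'$.
\end{proof}

\section{Extending a partial embedding}\label{sec:steps}

Throughout this section we work in the following setting.

\begin{setup}\label{set:step}
Fix a partial embedding and a set $W$ of free vertices. Partition $E$ into \emph{groups} of size at most $\DD$, so that all edges in a group $G$ meet $W$ in the same set $W_G$. Call $G$ \emph{active} if $W_G\ne\es$. Let $m_G$ be one more than the number of free vertices outside $W$ that lie in every edge of $G$. Define
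\[ \omega(G,G')=|W_G\cap W_{G'}|+\frac{|W_G||W_{G'}|}{\eps n}. \]
For $X\sub W_G$ let $h_{G,X}=\PP(B_G\mid\phi|_X)$, and put $h_G=h_{G,W_G}$. Let $x'_G=\PP(B_G\mid\phi|_W)$ be the risk of $G$ after embedding $W$.
\end{setup}

The event $B_G$ is invariant under permuting the free vertices common to all edges of $G$. In particular $h_{G,X}$ depends only on the set $\phi(X)$. We first show how to control the local quantities $h_G$, and in the last subsection we pass to the true risks $x'_G$.

\subsection{Influences}

The following level one inequality shows that symmetry forces small influences.

\begin{lem}\label{lem:bessel}
Let $\Y$ be a uniformly random $m$-subset of a finite set, let $b(\Y)\in[0,1]$, and put $h(y)=\E[b(\Y)\mid y\in\Y]$. Then $\Var h\le\E[b]/m$ for uniformly random $y$.
\end{lem}

\begin{proof}
Let $a=h-\E b$, which has mean zero. Its values at two distinct random points have non-positive covariance. So by Cauchy--Schwarz,
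\[ m\|a\|_2^2=\E\Big[b(\Y)\sum_{y\in\Y}a(y)\Big]\le(\E b)^{1/2}\big(m\|a\|_2^2\big)^{1/2}. \qedhere \]
\end{proof}

Let $X\sub W_G$ and $i\in W_G\sm X$. Condition on $\phi|_X$, and apply the lemma to the image of the set consisting of $i$ and the $m_G-1$ common free vertices outside $W$. This gives
\begin{equation}\label{eq:var}
\Var\big(h_{G,X\cup\{i\}}\bigm|\phi|_X\big)\le h_{G,X}/m_G .
\end{equation}

\begin{lem}\label{lem:swap}
For any group $G$ and distinct positions $i,j$ we have
\[ \E\big[(h_G-h_G^{ij})^2\bigm|\phi|_{W\sm\{i,j\}}\big]\le\frac{4}{\eps m_G}\,h_{G,W_G\sm\{i,j\}}. \]
\end{lem}

\begin{proof}
The left side vanishes unless exactly one of the two positions, say $i$, lies in $W_G$. Let $X=W_G\sm\{i\}$. Given $\phi|_X$ we can write $h_G-h_{G,X}=a(\phi(i))$, and then $h_G^{ij}-h_{G,X}=a(\phi(j))$. Under the stated conditioning, each of $\phi(i)$ and $\phi(j)$ is uniform on a subset of $U\sm\phi(X)$ of size at least $\eps n$. By \eqref{eq:var}, each of $a(\phi(i))$ and $a(\phi(j))$ has conditional second moment at most $h_{G,X}/(\eps m_G)$.
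\end{proof}

\subsection{Bounded interaction}

The next lemma is where hypercontractivity enters. Its hypothesis on a group $G$ involves neither $m_G$ nor the targets $\theta_{G'}$ of the other groups. This feature is what will allow us to use an unbounded number of layers.

\begin{lem}\label{lem:bounded}
There is a function $\Phi(\lambda,\theta)\in(0,\theta^2]$, depending only on $\DD$ and $\eps$, such that the following holds in Setup \ref{set:step}. Suppose that for each active group $G$ we have $\lambda_G>0$ and $\theta_G\in(0,1/4]$ with
\[ \sum_{G'\ne G}\frac{\omega(G,G')}{m_{G'}}\le\lambda_G \quad\text{and}\quad x_G\le\Phi(\lambda_G,\theta_G). \]
Then with probability at least $\prod_{G\text{ active}}(1-2\theta_G)$ we have $h_G<\theta_G$ for all active $G$.
\end{lem}

\begin{proof}
Let $\Phi(\lambda,\theta)$ be the minimum of $\theta^2$ and the constant $\zeta'$ from Lemma \ref{lem:ui} with $r=2^\DD/\eps$, $I=8\DD4^\DD\lambda/\eps$ and $\zeta=\theta^2$. Put $f_G=(1-h_G/\theta_G)_+$. For a set $\s$ of active groups let
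\[ R_\s=\prod_{G\in\s}f_G^2 \quad\text{and}\quad Z_\s=\E R_\s. \]
We prove by induction on $|\s|$ that
\begin{equation}\label{eq:ind}
\E[h_{G,X}R_\s]\le\theta_G^2Z_\s \quad\text{for all active }G\notin\s\text{ and all }X\sub W_G.
\end{equation}
As $f_G^2\ge1-2h_G/\theta_G$, this implies $Z_{\s\cup\{G\}}\ge(1-2\theta_G)Z_\s\ge Z_\s/2$. The lemma then follows, since $R_\s\le1$.

Fix $\s$, $G$ and $X$. We may assume $X\ne\es$, as $x_G\le\theta_G^2$. For a set $P$ of positions, let $\s-P$ consist of the groups $G'\in\s$ with $W_{G'}\cap P=\es$. By induction $Z_\s>0$ and $Z_{\s-P}\le2^{\DD|P|}Z_\s$. Define $g$ on $\binom{U}{|X|}$ by
\[ g(Y)=\big(\E[R_\s\mid\phi(X)=Y]/Z_\s\big)^{1/2}. \]
The left side of \eqref{eq:ind} equals $Z_\s\E[h_{G,X}g^2]$, and $\E h_{G,X}=x_G$. As $|X|\le k\le|U|/4$, it suffices to check the two hypotheses of Lemma \ref{lem:ui}.

For (a), condition on a set $P\sub X$ being mapped onto $T$ in a specified way. We have $R_\s\le R_{\s-P}$, which depends only on $\phi|_{W\sm P}$. The conditional law of $\phi|_{W\sm P}$ is its original law conditioned on avoiding $T$. This event has probability at least $\eps^{|T|}$, as there are at least $\eps n+|T|$ positions outside $W\sm P$. So the conditional expectation of $R_\s$ is at most $\eps^{-|T|}Z_{\s-P}\le r^{|T|}Z_\s$.

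For (b), first fix distinct positions $i,j$. Write $\s'=\s-\{i,j\}$, so that $|\s\sm\s'|\le2\DD$. Then
\[ \Big(\sqrt{R_\s}-\sqrt{R_\s^{ij}}\Big)^2\le2\DD\,R_{\s'}\sum_{G'\in\s\sm\s'}\theta_{G'}^{-2}\big(h_{G'}-h_{G'}^{ij}\big)^2 . \]
The factor $R_{\s'}$ is determined by $\phi|_{W\sm\{i,j\}}$. We apply Lemma \ref{lem:swap}, and then \eqref{eq:ind} for $\s'$ and $G'$, to obtain
\begin{equation}\label{eq:energy}
\E\Big[\Big(\sqrt{R_\s}-\sqrt{R_\s^{ij}}\Big)^2\Big]\le\frac{8\DD4^\DD}{\eps}\,Z_\s\sum_{G'\in\s\sm\s'}\frac1{m_{G'}} .
\end{equation}
Now choose $i\in X$ and a position $j\notin X$ uniformly at random. Let $\Y$ and $\Y'$ be the images of $X$ before and after the exchange. These form a uniformly random adjacent pair. Given $\Y$, the set $\Y'$ is independent of $\phi$, so $\E[R_\s\mid\Y,\Y']=Z_\s\,g(\Y)^2$. Symmetrically, $\E[R_\s^{ij}\mid\Y,\Y']=Z_\s\,g(\Y')^2$. By the triangle inequality for conditional $L^2$ norms, $Z_\s\E[(g(\Y)-g(\Y'))^2]$ is at most the average of the left side of \eqref{eq:energy}. Finally, for each $G'\in\s$ we have $|X|\,\PP(G'\notin\s')\le\omega(G,G')$. This proves (b).
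\end{proof}

\subsection{Weak interaction}

Lemma \ref{lem:bounded} may increase a risk by a large factor. When the interaction between groups is small, we can instead make all increases small. This holds even for a group whose risk is far from concentrated.

\begin{lem}\label{lem:weak}
In Setup \ref{set:step}, let $t\in(0,1]$, and suppose that every active group $G$ satisfies
\[ \sum_{G'\ne G}\frac{\omega(G,G')}{\sqrt{m_Gm_{G'}}}\le\eps\,(t/4)^{2\DD+1}. \]
Then with probability at least $(t/4)^N$ we have $h_G<x_G+t$ for all active $G$.
\end{lem}

\begin{proof}
This time put $f_G=\frac12(x_G+t-h_G)_+\in[0,1]$, and let $R_\s=\prod_{G\in\s}f_G$ and $Z_\s=\E R_\s$. We show by induction on $|\s|$ that $Z_{\s\cup\{G\}}\ge(t/4)Z_\s$ for all active $G\notin\s$. It suffices to prove
\begin{equation}\label{eq:cov}
\E[(h_G-x_G)R_\s]\le(t/2)Z_\s .
\end{equation}
We reveal the images of $W_G$ one at a time, and so write $h_G-x_G$ as a sum of martingale differences. Consider the difference at $i\in W_G$, and let $X$ be the set of earlier vertices. This difference is $a(\phi(i))$, where the function $a$ is determined by $\phi|_X$. On $U\sm\phi(X)$ it has mean zero, and by \eqref{eq:var} it has variance at most $1/m_G$.

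Let $j$ be a uniformly random position outside $X$, possibly equal to $i$. Averaging over $j$ shows that $\E[a(\phi(j))R_\s]=0$. Exchanging $i$ and $j$ preserves the law of $\phi$, so
\[ \E[a(\phi(i))R_\s]=\E\big[a(\phi(j))\,(R_\s^{ij}-R_\s)\big]. \]
Condition on a value $j\ne i$ and on $\phi|_{W\sm\{i,j\}}$, and put $\s'=\s-\{i,j\}$ as before. The conditional $L^2$ norm of $a(\phi(j))$ is at most $(\eps m_G)^{-1/2}$. By Lemma \ref{lem:swap}, that of $R_\s^{ij}-R_\s$ is at most $R_{\s'}\sum_{G'\in\s\sm\s'}(\eps m_{G'})^{-1/2}$. By induction $Z_{\s'}\le(4/t)^{2\DD}Z_\s$. We apply Cauchy--Schwarz, average over $j$ and sum over $i$, to find
\[ \E[(h_G-x_G)R_\s]\le\eps^{-1}(4/t)^{2\DD}Z_\s\sum_{G'\in\s}\frac{\omega(G,G')}{\sqrt{m_Gm_{G'}}}. \]
This implies \eqref{eq:cov}.
\end{proof}

\subsection{Depletion of the host}

The risk $x'_G$ differs from $h_G$ because the rest of $W$ uses up host vertices. We show that a large difference is less likely than the events provided by the last two lemmas.

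\begin{lem}\label{lem:deplete}
In Setup \ref{set:step}, suppose that every edge has at most $M$ free vertices, of which at most $w$ lie in $W$. Put $\beta=NM/(\eps n)$. Let $\Lambda,\lambda>0$ and
\[ s=\frac{\DD\beta}{\lambda}\Big(\Lambda+\frac wM(e^\lambda-1-\lambda)+\frac{\log2N}{N}\Big). \]
Then any event determined by $\phi|_W$ of probability at least $e^{-\Lambda N}$ contains an outcome with $x'_G\le h_G+s$ for all groups $G$.

Furthermore, embedding a single vertex that lies in no edge of $G$ always increases $x_G$ by at most $\DD\beta/N$.
\end{lem}

\begin{proof}
Fix $G$. Let $Q$ be the set of free vertices outside $W$ that lie in some edge of $G$, and let $q=|Q|\le\DD M$. If $q=0$ then $x'_G=h_G$, so suppose $q\ge1$. Reveal $\phi|_{W_G}$, and then reveal the rest of $\phi|_W$ one vertex at a time. The conditional probabilities of $B_G$ form a martingale from $h_G$ to $x'_G$ with at most $Nw$ steps.

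Consider a step with current value $x$ and with $u$ unused host vertices, and note that $u-q\ge\eps n$. If the next image is $y$ then the new value is $\PP(B_G\mid y\notin\phi(Q))$, where all probabilities are conditional on the past. So the increment is
\[ \frac{q}{u-q}\big(x-\PP(B_G\mid y\in\phi(Q))\big). \]
This is at most $b:=\DD M/(\eps n)=\DD\beta/N$ in absolute value. The same calculation gives the final statement of the lemma. By Lemma \ref{lem:bessel}, applied to $\phi(Q)$, the variance of the increment is at most $q/(\eps n)^2\le b^2/M$.

As $e^{\lambda z}\le1+\lambda z+(e^\lambda-1-\lambda)z^2$ for $|z|\le1$, we deduce
\[ \E\exp\big(\lambda(x'_G-h_G)/b\big)\le\exp\Big(\frac{Nw}{M}(e^\lambda-1-\lambda)\Big). \]
Markov's inequality gives $\PP(x'_G>h_G+s)\le e^{-\Lambda N}/(2N)$. A union bound over the groups completes the proof.
\end{proof}

\part{Layers and the embedding theorem}

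In Section \ref{sec:strategy} we define layers and deduce Theorem \ref{thm:main} from two results about them. These are proved in Sections \ref{sec:layer} and \ref{sec:construct}.

We will repeatedly use the rounding theorem of Beck and Fiala \cite{BF} in the following form. For any $z\in[0,1]^V$ there is a set $X\sub\{v:z_v>0\}$ such that $|e\cap X|$ is within $\DD$ of $\sum_{v\in e}z_v$ for every $e\in E$.

\section{Strategy}\label{sec:strategy}

\begin{defn}\label{def:layer}
Let $W$ be a set of free vertices. Let $L$ and $L'$ be disjoint sets of edges, called \emph{owners} and \emph{helpers}. The \emph{cell} of $v\in W$ is the set of vertices in $W$ that lie in exactly the same owners as $v$. We call $(W,L,L')$ an \emph{$(M,A)$-layer} if
\begin{enumerate}[(i)]
\item every edge of $H$ has at most $M$ free vertices,
\item every edge meeting $W$ is an owner or a helper, and every helper has at least $M/A$ free vertices outside $W$, and
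\item every vertex of $W$ lies in an owner, and every cell has size at least $M/A$.
\end{enumerate}
\end{defn}

The first result is purely combinatorial. It provides a chain of layers in which the helpers of each layer are the owners of the next.

\begin{thm}\label{thm:layers}
There is an integer $A=A(\DD)$ such that for any $M$ with $A\le M\le k$ the following holds. There are disjoint sets $W_0,\dots,W_J\sub V$, disjoint sets $L_1,\dots,L_J\sub E$, and numbers $M_0,\dots,M_J\in(0,M]$ with $\sum_{j\ge1}M_j\le2M$, such that
\begin{enumerate}[(1)]
\item every edge has at least $M/A$ vertices in $W_0\cup\dots\cup W_J$, and
\item for $0\le j\le J$, if the set of free vertices is $W_j\cup\dots\cup W_J$ then $(W_j,L_j,L_{j+1})$ is an $(M_j,A)$-layer, where $L_0=E\sm L_1$ and $L_{J+1}=\es$.
\end{enumerate}
\end{thm}

The second result embeds a single layer. The order of the quantifiers matters: the requirement $\theta'$ on the owners does not depend on the target $\eta$ for the helpers.

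\begin{lem}\label{lem:layer}
For any integer $A\ge1$ and $\theta\in(0,1]$ there is $\theta'>0$ such that for any $\eta\in(0,1]$ there is $\eta'>0$ for which the following holds. Let $(W,L,L')$ be an $(M,A)$-layer with $\beta:=NM/(\eps n)\le\eta'$. Suppose that all owners have risk at most $\theta'$ and all helpers have risk at most $\eta'$. Then $W$ can be embedded so that all owners have risk at most $\theta$, all helpers have risk at most $\eta$, and the risk of any other edge increases by at most $\beta/\eta'$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We start by choosing constants. Let $A$ be given by Theorem \ref{thm:layers}. Apply Lemma \ref{lem:layer} with $\theta=1/2$ to obtain $\theta'=\theta_1$, and then with $\eta=\theta_1$ to obtain $\eta'=\eta_1$. We may assume $\eta_1\le\theta_1\le1/2$. Apply the lemma again with $\theta=\eta=\eta_1/2$ to obtain $\theta_0$ and $\eta_0$. Let
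\[ \tau=\min\{\theta_0,\eta_0,\eta_1^2/8\},\qquad M=\tau\eps k/\DD,\qquad\delta\ll\sigma\ll\tau. \]
If $M\ge A$ we take the layers given by Theorem \ref{thm:layers}, and otherwise we take no layers. Let $W$ be the set of vertices that belong to no layer.

We embed $W$ first, using Setup \ref{set:step} with each edge forming its own group. In both cases all $m_e\ge M/A$. So for every edge $e$,
\[ \sum_{e'\ne e}\frac{\omega(e,e')}{m_{e'}}\le\Big(\DD k+\frac{Nk^2}{\eps n}\Big)\frac AM\le\frac{2\DD^2A}{\eps^2\tau}. \]
This bound depends only on $\DD$ and $\eps$. By Lemma \ref{lem:bounded}, with probability at least $(1-2\sigma)^N\ge e^{-4\sigma N}$ all $h_e\le\sigma$. We apply Lemma \ref{lem:deplete} with $\Lambda=4\sigma$, $\lambda=\sqrt\sigma$, and $k$ in place of both $M$ and $w$. There $\beta\le\DD/\eps$, and $(\log2N)/N\le\sigma$ as $N\ge1/\delta$. So we can embed $W$ with all risks at most $\sigma+6\DD^2\sqrt\sigma/\eps\le\tau$. If there are no layers then we are done.

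Otherwise we embed $W_0,\dots,W_J$ in order by Lemma \ref{lem:layer}. The numbers $\beta_j=NM_j/(\eps n)$ satisfy $\beta_j\le\tau M_j/M\le\tau$. For $W_0$ we use the constants $\theta_0,\eta_0$. Every edge is an owner or a helper of this layer, so afterwards all risks are at most $\eta_1/2$.

For $j\ge1$ we use the constants $\theta_1,\eta_1$. The layers with $j\geq 1$ in which a given edge is neither owner nor helper increase its risk by at most $\sum_{j\ge1}\beta_j/\eta_1\le\eta_1/4$ in total. So when we reach $W_j$, its helpers $L_{j+1}$ have risk at most $\eta_1$. Its owners $L_j$ have risk at most $\theta_1$, either because $j=1$ or because they were the helpers of the previous layer. Thus the lemma applies, and leaves these owners with risk at most $1/2$.

At the end all risks are at most $3/4$. As no vertex is free, they are all $0$.
\end{proof}

\section{Embedding a layer}\label{sec:layer}

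Here we prove Lemma \ref{lem:layer}. We first shrink the cells by a large constant factor using Lemma \ref{lem:bounded}. From then on the helpers have far more free vertices than remain in any cell, so the interaction is weak, and we exhaust the cells by repeated use of Lemma \ref{lem:weak}.

\begin{proof}[Proof of Lemma \ref{lem:layer}]
We may assume that each owner contains at most one cell. Indeed, in general an owner contains at most $A$ cells and a cell has at most $\DD$ owners. So we can colour the cells with $r=\DD A$ colours so that cells of the same colour have no common owner. We embed the colour classes in turn; each is a layer with the same owners and helpers. Put $\theta_r=\theta$ and obtain $\theta_{i-1}$ from $\theta_i$ by the special case. Only then put $\eta_r=\eta$, and obtain $\eta_{i-1}$ from $\theta_i$ and $\eta_i$. The general case follows with $\theta'=\theta_0$ and $\eta'=\min_i\eta_i/r$.

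Under this assumption, we let the owners of each cell form a group, called an \emph{owner group}. Every other edge forms its own group. Put
\[ \lambda_0=A(\DD+1)+1 \quad\text{and}\quad \theta'=\Phi(\lambda_0,\theta/4)/\DD. \]
Then each owner group has risk at most $\Phi(\lambda_0,\theta/4)\le\theta/4$. Given $\eta$, choose $\eta'\ll\alpha\ll\theta,\eta,1/A$, and put $M^*=4A\DD/\alpha$.

\medskip\noindent\emph{Case 1: $M<M^*$.}
We embed one vertex $v$ at a time. Let $t=\theta/(2M^*)$ and consider a random image of $v$. By Markov's inequality, the risk of the owner group of $v$ increases by at most $t$ with probability at least $t/2$. Each of the fewer than $\DD$ helpers containing $v$ has its risk multiplied by more than $2\DD/t$ with probability at most $t/(2\DD)$. So some image is good for all of them.

By the final statement of Lemma \ref{lem:deplete}, the vertices outside the edges of a given group add at most $\DD M^*\beta$ to its risk in total. So the owners finish with risk at most $3\theta/4+\DD M^*\beta$, and the helpers with risk at most $(2\DD/t)^{M^*}(\eta'+\DD M^*\beta)$. Other risks increase by at most $\DD M^*\beta$. As $\beta\le\eta'\ll\alpha$, these bounds suffice.

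\medskip\noindent\emph{Case 2: $M\ge M^*$.}
Let $\alpha_0=1$, $\alpha_1=\alpha$ and $\alpha_{i+1}=\alpha_i^{3/2}$ for $i\ge1$. Let $I\ge1$ be maximal with $\alpha_IM\ge4A\DD$. By repeated rounding there are sets $W=W^0\supset W^1\supset\dots\supset W^I$ such that $|e\cap W^i|$ is within $2\DD$ of $\alpha_i|e\cap W|$ for all $e$ and $i$; here we use $\alpha_{i+1}/\alpha_i\le1/2$. Put $W^{I+1}=\es$.

In step $i$, for $0\le i\le I$, we embed $W^i\sm W^{i+1}$. Each edge meets this set in at most $w_i=\min\{2\alpha_i,1\}M$ vertices. Each helper has $m_G\ge M/A$, and each owner group has
\[ m_G\ge\nu_i:=\frac{\alpha_{i+1}M}{4A\DD}. \]
For $i<I$ this holds as the cell retains at least $\alpha_{i+1}M/A-2\DD$ vertices, and for $i=I$ it holds as $\nu_I<1$. Note that $\nu_i\le M/A$. For fixed $G$, the first terms of $\omega(G,G')$ sum over $G'$ to at most $\DD w_i$, and the second terms sum to at most $\beta w_i^2/M$. The first term vanishes for two distinct owner groups.

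In step $0$ we use Lemma \ref{lem:bounded}. For an owner group $G$ we have
\[ \sum_{G'\ne G}\frac{\omega(G,G')}{m_{G'}}\le\DD A+\frac{\beta M}{\nu_0}\le\lambda_0, \]
as $\beta\ll\alpha$. For a helper the same sum is at most $4A\DD(\DD+1)/\alpha$, and its risk is at most $\eta'\ll\alpha$. So with probability at least $2^{-N}$ all active owner groups have $h_G<\theta/4$ and all active helpers have $h_G<\eta/4$. By Lemma \ref{lem:deplete} with $\Lambda=\lambda=1$, we can achieve this with all $x'_G\le h_G+3\DD\beta$.

In step $i\ge1$ we use Lemma \ref{lem:weak} with $t_i=2^{-i-2}\min\{\theta,\eta\}$. For every active $G$,
\[ \sum_{G'\ne G}\frac{\omega(G,G')}{\sqrt{m_Gm_{G'}}}\le\frac{\DD w_i}{\sqrt{\nu_iM/A}}+\frac{\beta w_i^2}{M\nu_i}=O_{A,\DD}\big(\alpha_i^{1/4}\big). \]
The $\alpha_i$ decay doubly exponentially, so for small $\alpha$ this is at most $\eps(t_i/4)^{2\DD+1}$ for all $i\ge1$. We apply Lemma \ref{lem:deplete} with $\Lambda=\log(4/t_i)$ and $\lambda=\log(1/\alpha_i)$. It gives an outcome with $h_G<x_G+t_i$ for all active $G$ and $x'_G\le h_G+s_i$ for all $G$, where
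\[ s_i\le\DD\beta\,\frac{\log(4/t_i)+3}{\log(1/\alpha_i)}. \]
As $\log(1/\alpha_i)=(3/2)^{i-1}\log(1/\alpha)$, for small $\alpha$ we have $\sum_{i\ge1}s_i\le\DD\beta$.

In every step the inactive groups have $h_G=x_G$. So the owners finish with risk at most $\theta/2+4\DD\beta$, the helpers finish with risk at most $\eta/2+4\DD\beta$, and other risks increase by at most $4\DD\beta$. Again these bounds suffice.
\end{proof}

\section{Constructing the layers}\label{sec:construct}

It remains to prove Theorem \ref{thm:layers}. The first subsection collects two tools. The second contains a sampling lemma that produces one layer, and the third iterates it.

\subsection{Tools}

We will make random choices that must succeed for every edge, although the dependency degree is unbounded. The following additive form of the Local Lemma is in the spirit of the partial resampling framework of Harris and Srinivasan \cite{HS}.

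\begin{lem}\label{lem:additive}
Let $(\psi_b)$ be a finite family of non-negative functions of independent random variables, partitioned into classes. Write $b\sim b'$ if $\psi_b$ and $\psi_{b'}$ lie in the same class or depend on a common variable. Suppose that $\sum_{b'\sim b}\E\psi_{b'}\le1/4$ for all $b$. Then with positive probability the sum of every class is less than $1$.
\end{lem}

\begin{proof}
For a set $\s$ of indices let $Z_\s=\E\prod_{\mathcal K}\big(1-\sum_{b\in\s\cap\mathcal K}\psi_b\big)_+$, where the product is over the classes. We show by induction on $|\s|$ that $Z_{\s\cup\{b\}}\ge(1-2\E\psi_b)Z_\s$ for $b\notin\s$. Let $\s'=\{b'\in\s:b'\not\sim b\}$. Removing indices increases every factor, so by independence $Z_\s-Z_{\s\cup\{b\}}\le\E[\psi_b]\,Z_{\s'}$. By induction $Z_\s\ge Z_{\s'}\prod_{b'\sim b}(1-2\E\psi_{b'})\ge Z_{\s'}/2$, as required.
\end{proof}

Our cells will come from sunflowers in the dual of $H$.

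\begin{defn}
Let $\es\ne T\sub E$. A \emph{sunflower with kernel $T$} is a set $Q\sub V$ such that $T\sub E(v)$ for all $v\in Q$, and the \emph{petals} $E(v)\sm T$ for $v\in Q$ are pairwise disjoint. Petals may be empty. An \emph{$\ell$-bouquet} $C$ with kernel $T_C$ is a non-empty set of vertices partitioned into sunflowers of size $\ell$, all with kernel $T_C$. We write $P_{C,v}=E(v)\sm T_C$.
\end{defn}

We find bouquets by the standard device of passing to a spread link, as in \cite{ALWZ}.

\begin{lem}\label{lem:bouquet}
Let $\es\ne T_0\sub E$, and let $Y$ be a set of at least $4\ell(4\DD\ell)^\DD$ vertices $v$ with $T_0\sub E(v)$. Then $Y$ contains an $\ell$-bouquet of size at least $\frac12(4\DD\ell)^{-\DD}|Y|$ whose kernel contains $T_0$.
\end{lem}

\begin{proof}
Write $Y_T=\{v\in Y:T\sub E(v)\}$. Choose $T\supset T_0$ maximal subject to $|Y_T|\ge(4\DD\ell)^{-|T|}|Y|$. Then $|T|\le\DD$ and $|Y_T|\ge4\ell$, and each edge outside $T$ contains at most $|Y_T|/(4\DD\ell)$ vertices of $Y_T$. So fewer than $\ell$ chosen vertices, together with the edges in their petals, cover fewer than $\ell+|Y_T|/4\le|Y_T|/2$ vertices of $Y_T$. We can therefore greedily remove sunflowers of size $\ell$ with kernel $T$ until half of $Y_T$ is used.
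\end{proof}

\subsection{Sampling}

In this subsection implicit constants depend only on $\DD$, unless a subscript indicates otherwise. We choose an integer $t$ large in terms of $\DD$, then an integer $K$ large in terms of $t$ and $\DD$, and put
\[ \gamma=K^{-3},\qquad p=K^{-4\DD},\qquad\ell'=K^{4\DD},\qquad\ell=K^{9\DD},\qquad D=K^{24\DD^2}. \]

\begin{defn}
Let $S\sub E$ and $X\sub V$. We call $(S,X)$ \emph{$m$-balanced} if $E(v)\sub S$ for all $v\in X$, and $m\le|e\cap X|\le Km$ for all $e\in S$.

A family $\p$ of $\ell'$-bouquets \emph{rests on} $S$ if all its petals are contained in $S$, and $\sum_{C\in\p}|C\cap e|/|C|\le2^\DD KD$ for all $e\in S$.
\end{defn}

The next lemma splits off a set $L$ of future owners from a balanced pair. The remainder is balanced with the same constant $K$, so the lemma can be iterated indefinitely.

\begin{lem}\label{lem:sample}
Suppose that $(S,X)$ is $m$-balanced with $m\ge D^3$, and that $\p$ rests on $S$. Then there are disjoint $L,S'\sub S$, a set $X'\sub X$ and a family $\p'$ resting on $S'$, such that
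\begin{enumerate}[(1)]
\item $(S',X')$ is $(m/D^2)$-balanced,
\item the bouquets of $\p'$ are subsets of $X$ of size at least $m/D$, and the union of their kernels is $L$, and
\item in each bouquet of $\p$, at least a quarter of the vertices have their petal contained in $L$.
\end{enumerate}
\end{lem}

\begin{proof}
For $T\sub S$ let $X_T=\{v\in X:T\sub E(v)\}$. Call a non-empty $T$ \emph{heavy} if $|X_T|\ge pm$. All singletons are heavy. For each heavy $T$, repeated use of Lemma \ref{lem:bouquet} gives a family $\cC_T$ of disjoint $\ell$-bouquets in $X_T$ that cover at least half of $X_T$, have kernels containing $T$, and have size at least $\ell m/D$. Let $\cC$ be the disjoint union of the families $\cC_T$. Each vertex lies in at most $2^\DD$ members of $\cC$. So for every $e\in S$,
\begin{equation}\label{eq:vol}
\sum_{C\in\cC}|C\cap e|\le2^\DD Km .
\end{equation}
In particular, $e$ belongs to at most $2^\DD KD$ of the kernels.

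\medskip\noindent\emph{The random choice.}
Select each $C\in\cC$ independently with probability $\gamma|C|/m\le\gamma K$, and let $\xi_C$ be the indicator that $C$ is selected. Define
\[ S'=\bigcup\{T_C:\xi_C=1\} \quad\text{and}\quad L=\bigcup\{T_C:C\in\cC,\ T_C\cap S'=\es\}. \]
Write $q(T)=\PP(T\sub S')$. For heavy $T$ we have $q(T)\ge1-e^{-\gamma|X_T|/2m}\ge\gamma|X_T|/(4m)$. By Harris's inequality \cite{Har}, increasing events are positively correlated, so $q(T)\ge(\gamma/4)^\DD\ge p$ whenever $|T|\le\DD$. Thus for all non-empty $T\sub S$ with $|T|\le\DD$, whether heavy or not,
\begin{equation}\label{eq:q}
q(T)\ge\max\big\{p,\ \gamma|X_T|/(4m)\big\}.
\end{equation}
For $v\in C\in\cC$ let $y_{C,v}=\mathbf 1[P_{C,v}\sub S']/q(P_{C,v})$. This has mean $1$ and lies in $[0,1/p]$. Put
\[ z_v=\sum_{C\in\cC:\,v\in C}\frac{\xi_C\,y_{C,v}}{|C|}\le\frac Dm \quad\text{and}\quad z(e)=\sum_{v\in e\cap X}z_v . \]

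Call a sunflower $Q$ of $C\in\cC$ \emph{bad} if $\sum_{v\in Q}y_{C,v}<\ell/2$. Call a sunflower of a bouquet in $\p$ \emph{bad} if more than half of its petals are not contained in $L$. We will find an outcome with the following property.
\begin{enumerate}
\item[($*$)] In each bouquet of $\cC$ or $\p$ fewer than half of the sunflowers are bad, and $z(e)<K/20$ for all $e\in S$.
\end{enumerate}

\noindent\emph{Why $(*)$ suffices.}
Statement (3) is immediate. For (2), consider each $C\in\cC$ with $T_C\cap S'=\es$. Each of its good sunflowers has at least $p\ell/2\ge\ell'$ petals contained in $S'$, and we keep $\ell'$ of the corresponding vertices. This gives an $\ell'$-bouquet with kernel $T_C$ and size at least $m/D$. Let $\p'$ consist of these bouquets. It rests on $S'$ by \eqref{eq:vol}.

For (1), note that $z_v>0$ implies $E(v)\sub S'$. Any $e\in S'$ contains a selected bouquet $C$, so $z(e)\ge|C|^{-1}\sum_{v\in C}y_{C,v}\ge1/4$. Let $m'=m/D^2\ge D$, and round the vector $(8m'z_v)\in[0,1]^X$ to a set $X'$. Then for all $e\in S'$,
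\[ m'\le2m'-\DD\le|e\cap X'|\le\tfrac25Km'+\DD\le Km'. \]

\noindent\emph{Sunflowers are rarely bad.}
We claim that each sunflower is bad with probability $e^{-\Omega(K)}$. First let $Q$ be a sunflower of $C\in\cC$. A kernel meets at most $\DD$ of its petals, so each $\xi_{C'}$ affects at most $\DD$ of the variables $y_{C,v}$ with $v\in Q$. Finner's inequality \cite{Fin} states that $\E\prod_if_i\le\prod_i\|f_i\|_\DD$ for non-negative functions of independent variables, provided each variable affects at most $\DD$ of the functions. Together with Hoeffding's lemma, for $\lambda>0$ it gives
\[ \E\exp\Big(\lambda\sum_{v\in Q}(1-y_{C,v})\Big)\le\exp\Big(\frac{\ell\DD\lambda^2}{8p^2}\Big). \]
Taking $\lambda=2p^2/\DD$, we see that $Q$ is bad with probability at most $\exp(-\ell p^2/2\DD)=e^{-\Omega(K)}$.

Now let $Q$ be a sunflower of a bouquet in $\p$. If $e\in S\sm L$ then every kernel in $\cC_{\{e\}}$ meets a selected kernel. So for all $e\in S$,
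\[ \mathbf 1[e\notin L]\le\sum_{C'\in\cC}a_{e,C'}\,\xi_{C'},\quad\text{where}\quad a_{e,C'}=\frac2m\sum_{C\in\cC_{\{e\}}:\ T_C\cap T_{C'}\ne\es}|C|. \]
By \eqref{eq:vol}, a given kernel meets $O(\gamma K)$ selected kernels in expectation, so the right side of this inequality has mean $O(\gamma K^2)=O(1/K)$. Also by \eqref{eq:vol}, we have $\sum_ea_{e,C'}=O(K)$ for each $C'$. We sum over the at most $\DD\ell'$ distinct edges in the petals of $Q$. This bounds the number of petals not contained in $L$ by a sum of independent variables in $[0,O(K)]$ with total mean $O(\ell'/K)\le\ell'/4$. By the Chernoff bound, $Q$ is bad with probability $e^{-\Omega(\ell'/K)}$. The claim follows.

\medskip\noindent\emph{Moments of $z(e)$.}
Next we claim that $\E[z(e)^s]=O_t(1)$ for $0\le s\le t$. The point is that this bound does not depend on $K$. We first show that
\begin{equation}\label{eq:planted}
\E[z(e)\mid\mathcal W\text{ is selected}]=O_t(1)\quad\text{for any }\mathcal W\sub\cC\text{ with }|\mathcal W|\le t\DD .
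\end{equation}
Let $T^*$ be the union of the kernels in $\mathcal W$, so $|T^*|\le t\DD^2$. Consider a petal $P=P_{C,v}$. The event $P\sm T^*\sub S'$ is independent of $\xi_C$ and of the variables indexed by $\mathcal W$. So, given that $\mathcal W\cup\{C\}$ is selected, the mean of $y_{C,v}$ is
\[ \frac{q(P\sm T^*)}{q(P)}\le\frac1{q(P\cap T^*)}, \]
by Harris's inequality. In any sunflower at most $|T^*|$ petals meet $T^*$. Hence each $C\in\mathcal W$ contributes at most $1+|T^*|/(p\ell)\le2$ to \eqref{eq:planted}. For the other bouquets, we group the terms according to $T=P\cap T^*$. By \eqref{eq:q}, their total contribution is at most
\[ \frac\gamma m\sum_{v\in e\cap X}\ \sum_{C\ni v}\frac1{q(P_{C,v}\cap T^*)}\le2^\DD\bigg(\gamma K+\sum_{\substack{\es\ne T\sub T^*\\|T|\le\DD}}\frac{\gamma|X_T|}{m\,q(T)}\bigg)=O_t(1). \]
This proves \eqref{eq:planted}.

For $s<t$, the function $z(e)^s$ is a non-negative combination of indicators of increasing events $\mathcal U$, each of whose minimal witnesses consists of at most $s\DD$ selected bouquets. Order the witnesses of $\mathcal U$, and partition $\mathcal U$ according to the first witness $\mathcal W$ that is selected. Given that $\mathcal W$ is selected, the event that it is the first is decreasing, whereas $z(e)$ is increasing. So Harris's inequality and \eqref{eq:planted} give $\E[z(e)\mathbf 1_{\mathcal U}]=O_t(\PP(\mathcal U))$. Therefore $\E[z(e)^{s+1}]=O_t(\E[z(e)^s])$, and the claim follows.

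\medskip\noindent\emph{Proof of $(*)$.}
We apply Lemma \ref{lem:additive} with the following classes.
\begin{itemize}
\item For each bouquet $C$ of $\cC$ or $\p$, the functions $\frac{2|Q|}{|C|}\mathbf 1[Q\text{ is bad}]$, over the sunflowers $Q$ of $C$.
\item For each $e\in S$, the functions $(20/K)^tz_{v_1}\cdots z_{v_t}$, over $(v_1,\dots,v_t)\in(e\cap X)^t$. These sum to $(20z(e)/K)^t$.
\end{itemize}
Property $(*)$ says exactly that every class has sum less than $1$. By the two claims, every class has total mean $O_t(K^{-t})$.

Say that a vertex $v$ is \emph{near} $C'\in\cC$ if some kernel in $\cC$ meets both $E(v)$ and $T_{C'}$. A function in our family can depend on $\xi_{C'}$ only if its sunflower or tuple has a vertex near $C'$. By \eqref{eq:vol}, each vertex is near $K^{O(1)}$ bouquets, and the vertices near a given bouquet are covered by $K^{O(1)}$ edges of $S$. In particular, each function depends on at most $tK^{O(1)}$ variables.

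Now fix $C'$. By \eqref{eq:vol} and the assumption that $\p$ rests on $S$, the sunflowers with a vertex near $C'$ have total weight $\sum2|Q|/|C|\le K^{O(1)}$. So their functions have total mean $K^{O(1)}e^{-\Omega(K)}$. Next, at most $K^{O(1)}m$ vertices of $X$ are near $C'$. Each lies in at most $\DD$ edges and has $z_v\le D/m$. So the functions of tuples that contain such a vertex have total mean at most
\[ tK^{O(1)}(20/K)^t\max_e\E[z(e)^{t-1}]=O_t\big(K^{O(1)-t}\big). \]

Altogether $\sum_{b'\sim b}\E\psi_{b'}=O_t(K^{O(1)-t})$ for every $b$, where the $O(1)$ in the exponent depends only on $\DD$. By the choice of $t$ and $K$ this is at most $1/4$. So $(*)$ holds with positive probability.
\end{proof}

\subsection{The chain}

The layers $W_1,\dots,W_J$ come from iterating Lemma \ref{lem:sample}. An edge that appears late in this chain, or not at all, has few vertices in these layers. The purpose of $W_0$ is to dispose of most of such an edge in a single step.

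\begin{proof}[Proof of Theorem \ref{thm:layers}]
Let $A=8KD^3$. Put $M_0=M$, and for $j\ge1$ put $M_j=MD^{-2(j-1)}$ and $m_j=M_j/K$. Let $J$ be minimal with $m_J<D^3$. As $M\ge A$ we have $J\ge2$.

Let $S_1=E$. Rounding the constant vector $2m_1/k$ gives $X_1\sub V$ such that $(S_1,X_1)$ is $m_1$-balanced. By Lemma \ref{lem:bouquet}, for each $e\in E$ there is an $\ell'$-bouquet $C_e\sub e\cap X_1$ of size at least $m_1/D$ whose kernel contains $e$. Each vertex lies in at most $\DD$ of these, so $\p_0=(C_e:e\in E)$ rests on $S_1$.

For $j=1,\dots,J-1$ we apply Lemma \ref{lem:sample} to $(S_j,X_j)$ and $\p_{j-1}$. We obtain $L_j\sub S_j\sm S_{j+1}$, an $m_{j+1}$-balanced pair $(S_{j+1},X_{j+1})$, and a family $\p_j$ resting on $S_{j+1}$. We put $L_J=S_J$. The sets $L_1,\dots,L_J$ are then disjoint. We define
\begin{align*}
W_0&=\bigcup_{e\notin L_1\cup L_2}\{v\in C_e\sm X_2:P_{C_e,v}\sub L_1\},\\
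W_j&=\bigcup_{C\in\p_j}\{v\in C:P_{C,v}\sub L_{j+1}\}\quad\text{for }1\le j<J,
\end{align*}
and $W_J=X_J$.

For $j\ge1$ we have $W_j\sub X_j$, and each $v\in W_j$ satisfies $E(v)\sub L_j\cup L_{j+1}$ and $E(v)\cap L_j\ne\es$. So $W_1,\dots,W_J$ are disjoint. A vertex of $W_0$ lies in an edge outside $L_1\cup L_2$, so it is not in $W_1$. It is also outside $X_2$, which contains $W_2,\dots,W_J$. Thus all the sets $W_j$ are disjoint. As $W_0\sub X_1$ and the sets $X_j$ are nested, balance gives Definition \ref{def:layer}(i) for every layer.

Next we check (iii). For $1\le j<J$, each $C\in\p_j$ contributes at least $m_j/(4D)$ vertices to $W_j$. This follows from Lemma \ref{lem:sample}(3) if $j<J-1$, and if $j=J-1$ then all of $C$ is included. These vertices all have the same set $T_C$ of owners. For $j=J$, every cell has size at least $1\ge M_J/A$. For $j=0$, each edge $e\notin L_1\cup L_2$ contributes at least
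\[ \frac{m_1}{4D}-Km_2\ge\frac{m_1}{8D} \]
vertices to $W_0$, all with the same set $T_{C_e}\sm L_1\ni e$ of owners. In each case the cells have size at least $M_j/A$.

Finally, for $1\le j\le J$ every edge of $L_j$ has at least $m_j/(4D)\ge M_{j-1}/A$ vertices in $W_j$. This holds by Lemma \ref{lem:sample}(2) and the previous paragraph if $j<J$, and by balance if $j=J$. This completes the verification of (ii). It also gives statement (1) of the theorem for the edges of $L_1\cup L_2$, and we have just seen that every other edge has at least $M/A$ vertices in $W_0$.
\end{proof}

\section*{Concluding remarks}

Our value of $\delta$ comes from iterating the function $\Phi$ a number of times that grows rapidly with $\DD$, and it is presumably far from the truth. We expect that $\delta$ can be taken of order $1/\DD$, as in the theorems of Tur\'an and de Caen.

It is also natural to ask for spanning embeddings under a minimum degree condition. For perfect matchings in large hosts, conditions that are independent of the uniformity were obtained by Ferber and Jain \cite{FJ}. Our argument does not reach the spanning case, as it relies on a reserve of $\eps n$ host vertices throughout. The following form of the Sauer--Spencer Theorem would answer both questions. It asks to remove a factor of $k$ from the packing theorem of Lu and Sz\'ekely \cite{LS}.

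\begin{conjecture}
There is an absolute constant $c>0$ such that for all $k$ and $n$ the following holds. Any two $k$-graphs on $n$ vertices whose maximum degrees satisfy $\DD_1\DD_2\le c\binom{n-1}{k-1}$ have edge-disjoint copies in $\binom{[n]}{k}$.
\end{conjecture}

Finally, the main use of symmetry in our proof is through \eqref{eq:var}, which says that every restriction of an event has small influences. It would be interesting to find the right notion of a global event for which Theorem \ref{thm:lll} remains true. A first test case is that of events invariant under a transitive group of permutations of their variables.

\begin{thebibliography}{99}

\bibitem{ALWZ} R. Alweiss, S. Lovett, K. Wu and J. Zhang, Improved bounds for the sunflower lemma, \emph{Ann. of Math.} 194 (2021), 795--815.

\bibitem{BF} J. Beck and T. Fiala, ``Integer-making'' theorems, \emph{Discrete Appl. Math.} 3 (1981), 1--8.

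\bibitem{Con} D. Conlon, Hypergraph packing and sparse bipartite Ramsey numbers, \emph{Combin. Probab. Comput.} 18 (2009), 913--923.

\bibitem{EL} P. Erd\H{o}s and L. Lov\'asz, Problems and results on 3-chromatic hypergraphs and some related questions, in \emph{Infinite and Finite Sets}, North-Holland, 1975, 609--627.

\bibitem{FJ} A. Ferber and V. Jain, Uniformity-independent minimum degree conditions for perfect matchings in hypergraphs, arXiv:1903.12207.

\bibitem{Fin} H. Finner, A generalization of H\"older's inequality and some probability inequalities, \emph{Ann. Probab.} 20 (1992), 1893--1901.

\bibitem{Fra} P. Frankl, Improved bounds for Erd\H{o}s' Matching Conjecture, \emph{J. Combin. Theory Ser. A} 120 (2013), 1068--1072.

\bibitem{HS} D. G. Harris and A. Srinivasan, The Moser--Tardos framework with partial resampling, \emph{J. ACM} 66 (2019), Article 36.

\bibitem{Har} T. E. Harris, A lower bound for the critical probability in a certain percolation process, \emph{Proc. Cambridge Philos. Soc.} 56 (1960), 13--20.

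\bibitem{IKK} E. Iarovikova, M. Koshelev, A. Kupavskii, F. Noskov, Y. Shubin, G. Sokolov, N. Terekhov and A. Tian, The Erd\H{o}s matching conjecture for large $n$, arXiv:2612.23446.

\bibitem{Kee} P. Keevash, Hypergraph Tur\'an problems, in \emph{Surveys in Combinatorics 2011}, Cambridge University Press, 83--140.

\bibitem{KLLM} P. Keevash, N. Lifshitz, E. Long and D. Minzer, Global hypercontractivity and its applications, arXiv preprint, 2021.

\bibitem{codes} P. Keevash, N. Lifshitz, E. Long and D. Minzer, Forbidden intersections for codes, \emph{J. London Math. Soc.} 108 (2023), 2037--2083.

\bibitem{KL} N. Keller and N. Lifshitz, The junta method for hypergraphs and the Erd\H{o}s--Chv\'atal simplex conjecture, \emph{Adv. Math.} 392 (2021), 107991.

\bibitem{KLM} N. Keller, N. Lifshitz and O. Marcus, Sharp hypercontractivity for global functions, arXiv:2307.01356.

\bibitem{Ling} Z. Ling, On the Erd\H{o}s matching conjecture and its rainbow version, arXiv:2612.27190.

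\bibitem{LS} L. Lu and L. Sz\'ekely, Using Lov\'asz Local Lemma in the space of random injections, \emph{Electron. J. Combin.} 14 (2007), R63.

\bibitem{RRT} V. R\"odl, A. Ruci\'nski and A. Taraz, Hypergraph packing and graph embedding, \emph{Combin. Probab. Comput.} 8 (1999), 363--376.

\bibitem{SaSp} N. Sauer and J. Spencer, Edge disjoint placement of graphs, \emph{J. Combin. Theory Ser. B} 25 (1978), 295--302.

\bibitem{She} J. B. Shearer, On a problem of Spencer, \emph{Combinatorica} 5 (1985), 241--245.

\end{thebibliography}

\end{document}
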